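\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Finite time front formation for the SQG \\ and modified SQG equations on the half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The surface quasi-geostrophic (SQG) equation is a model for the formation of sharp temperature fronts. We prove that such fronts do form from smooth data in the presence of a wall. We treat the half-plane and all the Biot--Savart laws $u=\nabla^\perp(-\Delta)^{-1+\alpha}\omega$ with $\alpha\in(0,1)$, the SQG case being $\alpha=\frac12$. Suppose that the datum is odd, is nonnegative on the right quadrant, and equals its maximum outside a strip. Then after a finite time every admissible weak solution is exactly a step function near the origin. Its jump lies on a segment that enters the interior of the domain and has length at least $ct^{1/2\alpha}$. For $\alpha<\frac12$ the data may be compactly supported. No continuous solution of the 2D Euler equations ($\alpha=0$) with such compactly supported data behaves in this way. The proof rests on an exact identity, which shows that the images of a defect in the scalar cancel at most half of the drift that carries the defect away.
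\end{abstract}

\section{Introduction}

Constantin, Majda and Tabak \cite{CMT} began the mathematical study of the SQG equation with a question from meteorology: can a smooth temperature field turn into a sharp front in finite time? A front is a curve across which the temperature jumps. Once present, it can be evolved by contour dynamics \cite{Rod,CCCGW}. The question is whether the equation creates it.

\subsubsection*{The SQG and modified SQG equations}

We work on the half-plane $D:=\R\times\R^+$ with the equation
\begin{equation}\label{eq}
\partial_t\omega+u\cdot\nabla\omega=0
\end{equation}
and the Biot--Savart law
\begin{equation}\label{bs}
u(x,t):=\int_D\left(\frac{(x-y)^\perp}{|x-y|^{2+2\alpha}}-\frac{(x-\bar y)^\perp}{|x-\bar y|^{2+2\alpha}}\right)\omega(y,t)\,dy .
\end{equation}
Here $z^\perp:=(z_2,-z_1)$ and $\bar z:=(z_1,-z_2)$. Up to a constant factor, $u=\nabla^\perp(-\Delta)^{-1+\alpha}\omega$ with the Dirichlet Laplacian. For $\alpha=0$ this is the 2D Euler equation. Bounded integrable vorticity is then transported by homeomorphisms, so continuous data never produce fronts. The SQG equation is the case $\alpha=\frac12$.

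The early rigorous results on SQG fronts were negative. C\'ordoba \cite{Cor} excluded the closing saddle proposed in \cite{CMT}. C\'ordoba and Fefferman \cite{CF} showed that two level curves of a smooth solution cannot meet along a whole arc, as long as the growth of the velocity is controlled. Very recently, Silvestre showed that smooth SQG solutions on the torus can become singular in finite time; we know this work only through the account in \cite{BXX}.

\subsubsection*{Singularities in domains with boundaries}

Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ} proved that for $\alpha\in(0,\frac1{24})$, two patches of opposite signs attached to $\partial D$ can lose regularity in finite time. Their geometry goes back to the Euler example of Kiselev and \v Sver\'ak \cite{KS}, and we use it as well. Gancedo and Patel \cite{GP} reached $\alpha<\frac16$. Zlato\v s \cite{Zla} reached $\alpha\le\frac14$ and obtained blow-up from smooth data. Further developments include the well-posedness theory of Jeong, Kim and Yao \cite{JKY}, more general kernels \cite{MTXX}, and touching patches in the plane \cite{JZ}.

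These singularity proofs argue by contradiction and show that a regular solution cannot be continued. They do not describe what comes afterwards, and the collision that they exploit takes place at one point of the wall. They also rely on pointwise bounds for the velocity in the worst possible configuration of the scalar. A nearly optimal form of such bounds stops working at $\alpha\approx0.257$, see \cite{Zla}. For $\alpha\ge\frac12$ a bounded scalar gives no pointwise bound on the velocity at all.

\subsubsection*{The main results}

Let $Q:=\R^+\times\R^+$ and $Q_\rho:=(0,\rho)^2$. We consider weak solutions that are odd in $x_1$, satisfy $0\le\omega\le1$ on $Q$, and carry no scalar across the axis $x_1=0$. We call them \emph{admissible}; see Definition~\ref{D.adm}. The last condition is automatic when $\alpha<\frac12$. No regularity is assumed, so the results do not depend on uniqueness.

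\begin{theorem}\label{T.main}
For each $\alpha\in(0,1)$ there are $c,C>0$ with the following property. Let $0<\eps<R\le\infty$, with $R=\infty$ if $\alpha\ge\frac12$. Let $\omega_0$ be measurable and odd in $x_1$, with
\begin{equation}\label{data}
0\le\omega_0\le1\ \text{ on } Q,\qquad \omega_0=1\ \text{ on }(\eps,R)\times(0,R).
\end{equation}
Then there is a global admissible solution with datum $\omega_0$. Every admissible solution with this datum satisfies
\begin{equation}\label{front}
\omega(x,t)=\sgn x_1\qquad\text{for a.e. } x\in\big(-ct^{1/2\alpha},ct^{1/2\alpha}\big)\times\big(0,ct^{1/2\alpha}\big)
\end{equation}
at each time $t$ of its existence with $C\eps^{2\alpha}\le t\le cR^{2\alpha}$.
\end{theorem}

The basic example is $\omega_0(x)=g(x_1)$, where $g\in C^\infty(\R)$ is odd and nondecreasing, and $g=1$ on $[1,\infty)$. On the whole plane this smooth transition layer is a steady state. Next to a wall, it turns into a sharp front which stays forever and whose length tends to infinity. For $\alpha<\frac12$ we may also take $\omega_0\in C_c^\infty(\overline D)$. To our knowledge, this is the first proof that smooth data for one of these equations produce a jump along a curve.

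The theorem also says that the cross $\sgn(x_1)\sgn(x_2)$ of Bahouri and Chemin \cite{BC} attracts solutions in finite time on each bounded set, for every $\alpha\in(0,1)$. If $\alpha<\frac12$ and $\omega_0$ is a pair of patches as in \cite{KRYZ}, it says that the two patches come to share a segment. In particular, they cannot persist as an odd $C^1$ patch solution in the sense of \cite{KRYZ}.

For the SQG equation, the condition on the flux across the axis can fail only if the solution is already discontinuous there. This gives the following.

\begin{corollary}\label{C.cont}
Let $\alpha\in(0,\frac12]$, and let $\omega_0$ be as in Theorem~\ref{T.main} with $C\eps^{2\alpha}\le cR^{2\alpha}$. Let $\omega$ be any weak solution on $[0,T)$ with datum $\omega_0$ that is odd in $x_1$ and has $0\le\omega\le1$ on $Q$. If $T>C\eps^{2\alpha}$, then for some $t<T$ the function $\omega(\cdot,t)$ is not continuous in the open half-plane.
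\end{corollary}

When $\alpha<\frac12$, an exact plateau is not needed. The next theorem covers, for instance, $\omega_0=\tanh x_1$.

\begin{theorem}\label{T.stable}
For each $\alpha\in(0,\frac12)$ there are $\eta\in(0,1)$ and $c,C>0$ such that the following holds. Replace the last condition in \eqref{data} by $\omega_0\ge1-\eta$ on $(\eps,R)\times(0,R)$. Then every solution obtained from the regularization in Proposition~\ref{P.exist} satisfies $\omega(\cdot,t)\ge1-\eta$ a.e.\ on $Q_{ct^{1/2\alpha}}$ whenever $C\eps^{2\alpha}\le t\le cR^{2\alpha}$.
\end{theorem}

These results do not settle front formation without a boundary, and they do not cover solutions that break the odd symmetry. For $\alpha\ge\frac12$ the velocity is unbounded at the wall. We claim no classical solution in that range, and our data do not decay there. We expect that a plateau of finite length is undercut at once when $\alpha\ge\frac12$, but we do not prove this. The same threshold appears in \cite{BXX} for touching traveling patches.

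Let us describe the proof. We follow the \emph{defect} $\nu:=1-\omega\ge0$ on $Q$. The cross generates a flow $2V$ that moves toward the origin along the wall and leaves along the axis. The defect modifies this flow through a symmetric kernel, which comes from its images, and through an antisymmetric one. The symmetric part cancels at most $V$, whatever the shape of the defect and whatever $\alpha$ is. The antisymmetric part contains the singularity of the kernel. It is invisible to linear test functions, and in general its singular part is superlinear in the mass of $\nu$. We use these two facts to push the defect out of smaller and smaller neighborhoods of the origin. One step takes time of order $r^{2\alpha}$ at scale $r$, so the process ends in finite time. The same mechanism then opens the front, going from small scales to large ones.

Several tools are classical. The symmetrized weak form is that of Delort \cite{Del} and Schochet \cite{Sch}; see \cite{Res,CCCGW} for weak solutions of the present equations. Iftimie, Sideris and Gamblin \cite{ISG} used the sign of the image terms to move the center of mass of Euler vorticity in a quadrant. Confining a one-signed scalar by test functions goes back to \cite{Mar,ISG}. The iteration in Lemma~\ref{L.barrier} is De Giorgi's \cite{DG}, which Caffarelli and Vasseur \cite{CV} brought to the SQG equation. What is new here is the identity for the defect in Lemma~\ref{L.drift} and its use at all scales.

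Below, $c,C,c_0,C_0,\dots$ are positive constants that depend only on $\alpha$ and on any parameters shown as subscripts. The constants $c$ and $C$ may change from line to line. Integrals without a domain are over $Q$.

\section{Weak solutions and singular velocity fields}\label{S.weak}

\subsubsection*{The Biot--Savart law in the quadrant}

Let $\tilde y:=(-y_1,y_2)$ and $k(z):=|z|^{-2-2\alpha}$. For $\omega$ odd in $x_1$, the law \eqref{bs} becomes $u(x)=\int(A+S)(x,y)\,\omega(y)\,dy$, where
\begin{align*}
A_1&:=(x_2-y_2)\,[k(x-y)-k(x-\tilde y)], & S_1&:=-(x_2+y_2)\,[k(x-\bar y)-k(x+y)],\\
A_2&:=(y_1-x_1)\,[k(x-y)-k(x-\bar y)], & S_2&:=(x_1+y_1)\,[k(x-\tilde y)-k(x+y)].
\end{align*}
For $x,y\in Q$ all four brackets are nonnegative and symmetric in $x,y$. Hence $A(y,x)=-A(x,y)$ and $S_1\le0\le S_2$. We also have
\begin{equation}\label{Abound}
|A(x,y)|\le\frac2{|x-y|^{1+2\alpha}},\qquad\text{and}\qquad |A(x,y)|\le\frac{C|x|}{|y|^{2+2\alpha}}\quad\text{if }|y|\ge2|x|.
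\end{equation}
The second bound follows from $|x-\tilde y|^2-|x-y|^2=4x_1y_1$ and its analog for $\bar y$.

Write $S[f](x):=\int S(x,y)f(y)\,dy$, and write $u[f]$ for the velocity generated by the odd extension of $f$. Let $V:=S[1]$. Integrating first in $y_2$ gives
\begin{equation}\label{V1}
\begin{split}
V_1(x)&=-\frac1{2\alpha}\int_0^\infty\Big[\big((x_1-s)^2+x_2^2\big)^{-\alpha}-\big((x_1+s)^2+x_2^2\big)^{-\alpha}\Big]ds\\
&=-\frac1\alpha\int_0^{x_1}(s^2+x_2^2)^{-\alpha}ds ,
\end{split}
\end{equation}
and $V_2(x_1,x_2)=-V_1(x_2,x_1)$. Thus $V$ is homogeneous of degree $1-2\alpha$, and
\begin{equation}\label{Vlow}
-V_1(x)\ge x_1|x|^{-2\alpha},\qquad V_2(x)\ge x_2|x|^{-2\alpha}.
\end{equation}
Moreover, $V=(-\partial_2\Psi,\partial_1\Psi)$ with $\Psi(x):=\frac1\alpha\int_0^{x_1}\!\int_0^{x_2}|y|^{-2\alpha}dy$, and $\Psi$ vanishes on $\partial Q$.

Fix $a\in(\max\{0,2\alpha-1\},\alpha)$. Since $(s^2+x_2^2)^{-\alpha}\le x_2^{-a}s^{a-2\alpha}$, we have $|V_1|\le Cx_2^{-a}$ on $Q_1$. Hence $V\in L^q(Q_1)$ for some $q>1/\alpha$. Put $p:=1-1/q$. H\"older's inequality and scaling show that
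\begin{equation}\label{Vint}
p>1-\alpha,\qquad \int_{Q_\rho}f\,|V|\le C\rho^{3-2\alpha}\Big(\rho^{-2}\int_{Q_\rho}f\Big)^p\quad\text{whenever }0\le f\le1 .
\end{equation}
Finally, if $\alpha<\frac12$ and $f$ is bounded, then $u[f]$ is continuous, divergence free, tangent to $\partial Q$, and
\begin{equation}\label{ubound}
|u[f](x)|\le\|f\|_\infty\int(|A|+|S|)(x,y)\,dy\le C\|f\|_\infty|x|^{1-2\alpha}.
\end{equation}

\subsubsection*{The definition of admissible solutions}

Let $\phi\in C_c^2(\overline Q)$; it need not vanish on $\partial Q$. For bounded $f,g$ define
\begin{align*}
\cA_\phi(f,g)&:=\frac12\iint\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot A(x,y)\,f(x)g(y)\,dx\,dy,\\
\cN_\phi(f)&:=\cA_\phi(f,f)+\int f\,S[f]\cdot\nabla\phi .
\end{align*}
The form $\cA_\phi$ is symmetric. By \eqref{Abound} and \eqref{Vint}, both expressions are given by kernels in $L^1(Q\times Q)$ for every $\alpha\in(0,1)$. For $\alpha\le\frac12$, antisymmetry of $A$ gives $\cN_\phi(f)=\int f\,u[f]\cdot\nabla\phi$. When $\alpha=\frac12$, the velocity is a principal value integral which converges in $L^2_{\rm loc}$.

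\begin{definition}\label{D.adm}
An admissible solution of \eqref{eq}--\eqref{bs} on $[0,T)$ is a weak-$*$ continuous map $\omega:[0,T)\to L^\infty(D)$ that is odd in $x_1$, has $0\le\omega\le1$ on $Q$, and satisfies
\begin{equation}\label{weak}
\int\omega(\cdot,t)\phi-\int\omega(\cdot,0)\phi=\int_0^t\cN_\phi(\omega(\cdot,s))\,ds
\end{equation}
for all $t\in[0,T)$ and $\phi\in C_c^2(\overline Q)$.
\end{definition}

As usual, \eqref{weak} extends to test functions that depend on time. The class is invariant under time shifts and under the scaling $\omega(x,t)\mapsto\omega(\sigma x,\sigma^{2\alpha}t)$.

For $\alpha\le\frac12$, a \emph{weak solution} means a weak-$*$ continuous $\omega$ with $\frac d{dt}\int_D\omega f=\int_D\omega\,u\cdot\nabla f$ for all $f\in C^2_c(\overline D)$, in integrated form. Admissible solutions are weak solutions, since only the odd part of $f$ contributes. The next lemma is a converse.

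\begin{lemma}\label{L.auto}
Let $\omega$ be a weak solution that is odd in $x_1$ and has $0\le\omega\le1$ on $Q$. It is admissible if $\alpha<\frac12$. It is also admissible if $\alpha=\frac12$ and $\omega(\cdot,t)$ is continuous in $D$ for each $t$.
\end{lemma}

\begin{proof}
Use $f(x)=\phi(x)\chi(x_1/h)$, where $\chi$ is smooth, $\chi=0$ on $(-\infty,\frac12]$, and $\chi=1$ on $[1,\infty)$. Let $W_h:=(0,h)\times(0,N)$, with $N$ fixed. It suffices to show that $h^{-1}\int_{W_h}\omega|u_1|$ is bounded and tends to zero for each $t$ as $h\to0$. For $\alpha<\frac12$ this holds because $u_1$ is continuous and vanishes on the axis.

Let $\alpha=\frac12$. On bounded sets, $u_1$ is the sum of a bounded function and a Riesz transform of a bounded, compactly supported function, both odd in $x_1$. The latter is in BMO and has mean zero on each square centered on the axis. The John--Nirenberg inequality \cite{Stein} bounds its mean square on these squares, so $h^{-1}\int_{W_h}u_1^2\le C_N$. A continuous odd $\omega$ vanishes on the axis, so $h^{-1}\int_{W_h}\omega^2\to0$. The Cauchy--Schwarz inequality finishes the proof.
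\end{proof}

\begin{proposition}\label{P.exist}
Let $\alpha\in(0,1)$. Each measurable odd $\omega_0$ with $0\le\omega_0\le1$ on $Q$ is the datum of a global admissible solution.
\end{proposition}

\begin{proof}
Replace $k(z)$ by $(|z|^2+n^{-2})^{-1-\alpha}$, and replace $\omega_0$ by the extension of $\omega_0\chi_{Q_n}$ to $\R^2$ that is odd in both variables. The Biot--Savart kernel is now divergence free and smooth, with bounded derivatives. Picard iteration gives a unique global solution $\omega_n$, transported by a smooth area preserving flow. By uniqueness $\omega_n$ keeps both symmetries, so the flow preserves $Q$. Hence $0\le\omega_n\le1$ on $Q$, and $\omega_n$ satisfies \eqref{weak} with regularized kernels $A^n,S^n$.

These kernels converge to $A,S$ pointwise. Each regularized bracket lies between zero and the original one, so the kernel of $\cN^n_\phi$ converges to that of $\cN_\phi$ in $L^1(Q\times Q)$. In particular, the functions $t\mapsto\int\omega_n\phi$ are uniformly Lipschitz. Along a subsequence, $\omega_n(\cdot,t)\to\omega(\cdot,t)$ weak-$*$ for every $t$. Then $\omega_n(x,t)\omega_n(y,t)$ converges weak-$*$ on $Q\times Q$, and \eqref{weak} passes to the limit.
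\end{proof}

\section{Estimates on the motion of the defect}\label{S.est}

From now on, $\omega$ is an admissible solution and $\nu:=1-\omega$ on $Q$.

\subsection{The drift identity}

\begin{lemma}\label{L.drift}
Let $v:=V+S[1-\nu]$. For each $C^2$ function $\phi(x,t)$ with compact support in $x\in\overline Q$,
\begin{equation}\label{drift}
\frac d{dt}\int\nu\phi=\int\nu\,(\partial_t\phi+v\cdot\nabla\phi)-\cA_\phi(\nu,\nu).
\end{equation}
Moreover, $2V_1\le v_1\le V_1$ and $V_2\le v_2\le2V_2$.
\end{lemma}

\begin{proof}
The bounds on $v$ follow from $0\le\nu\le1$ and $S_1\le0\le S_2$. To prove \eqref{drift}, we first note that
\begin{equation}\label{pv}
{\rm p.v.}\int A(y,x)\,dx=V(y)\qquad\text{for }y\in Q.
\end{equation}
Indeed, $A_1(y,x)=\frac1{2\alpha}\partial_{x_2}\big(|y-x|^{-2\alpha}-|y-\tilde x|^{-2\alpha}\big)$. Integrate this over $Q\setminus B(y,h)$. The boundary term on the small circle tends to zero, since $|y-x|$ is constant on it. The term on the wall is the first integral in \eqref{V1}. Exchanging the coordinates gives the second component.

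Next we show that each $g\in L^\infty(Q)$ satisfies
\begin{equation}\label{A1g}
2\cA_\phi(1,g)=\int g\,V\cdot\nabla\phi-\int S[g]\cdot\nabla\phi .
\end{equation}
Both sides integrate $g$ against an $L^1$ function, so we may assume $g\in C_c^\infty(Q)$. Restrict the integral defining $\cA_\phi$ to $|x-y|>h$, separate its two terms, and let $h\to0$. Antisymmetry of $A$ and \eqref{pv} give
\[
2\cA_\phi(1,g)=\int\big(u[g]-S[g]\big)\cdot\nabla\phi+\int g\,V\cdot\nabla\phi .
\]
The field $u[g]$ is smooth, divergence free and tangent to $\partial Q$. Hence $\int u[g]\cdot\nabla\phi=0$, and \eqref{A1g} follows.

Taking $g=1$ gives $\cA_\phi(1,1)=0$. Also $\int V\cdot\nabla\phi=0$, because $\Psi$ vanishes on $\partial Q$. Therefore
\begin{align*}
\cA_\phi(1-\nu,1-\nu)&=-\int\nu\,V\cdot\nabla\phi+\int S[\nu]\cdot\nabla\phi+\cA_\phi(\nu,\nu),\\
\int(1-\nu)\,S[1-\nu]\cdot\nabla\phi&=-\int S[\nu]\cdot\nabla\phi-\int\nu\,S[1-\nu]\cdot\nabla\phi .
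\end{align*}
Adding these yields
\begin{equation}\label{alg}
-\cN_\phi(1-\nu)=\int\nu\,v\cdot\nabla\phi-\cA_\phi(\nu,\nu),
\end{equation}
and \eqref{drift} follows from \eqref{weak}.
\end{proof}

By \eqref{Vlow}, at any point where a function $\Phi$ has $\partial_1\Phi\ge0\ge\partial_2\Phi$, we get
\begin{equation}\label{sign}
v\cdot\nabla\Phi\le-|x|^{-2\alpha}\big(x_1|\partial_1\Phi|+x_2|\partial_2\Phi|\big).
\end{equation}
This holds with no information on the shape or the size of $\nu$.

\subsection{The antisymmetric term}

We measure the density of the defect at scale $\rho$ and above by
\[
M(\rho,t):=\sup_{\sigma\ge\rho}\Big(\frac\rho\sigma\Big)^\alpha\frac1{\sigma^2}\int_{Q_\sigma}\nu(\cdot,t).
\]
Then $M\le1$, and $M(\rho',t)\le(\rho'/\rho)^\alpha M(\rho,t)$ when $\rho'\ge\rho$. Let $\jx:=1+|x|$, and for $d\in(0,1]$ put
\[
b_d(x,t):=\int_{Q\cap\{|x-y|\ge d\jx\}}|A(x,y)|\,\nu(y,t)\,dy .
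\]

\begin{lemma}\label{L.rem}
(a) We have $b_d(x,t)\le Cd^{-3}\jx^{1-2\alpha}M(\jx,t)$.

(b) Let $d\le\frac12$ and $\phi\in C_c^2(\overline Q)$. Suppose that $E\subseteq Q$ contains $Q\cap B(x,d\jx)$ whenever $\nabla\phi(x)\ne0$. Then
\[
|\cA_\phi(\nu,\nu)|\le C\|\nabla^2\phi\|_\infty\Big(\int_E\nu\Big)^{2-\alpha}+\int\nu\,|\nabla\phi|\,b_{d/2}.
\]
\end{lemma}

\begin{proof}
(a) Let $\rho:=\jx$. By the first bound in \eqref{Abound}, the points $y\in Q_{2\rho}$ contribute at most $Cd^{-3}\rho^{1-2\alpha}M(\rho,t)$. By the second, the set $Q_{2^{j+1}\rho}\setminus Q_{2^j\rho}$ with $j\ge1$ contributes at most $C2^{-j\alpha}\rho^{1-2\alpha}M(\rho,t)$. Now sum over $j$.

(b) Call a pair $(x,y)$ near if $|x-y|<d\min\{\jx,\langle y\rangle\}$. This relation is symmetric. If the integrand of $\cA_\phi$ is nonzero at a near pair, then $x,y\in E$. So the near pairs contribute at most
\[
C\|\nabla^2\phi\|_\infty\int_E\int_E\frac{\nu(x)\nu(y)}{|x-y|^{2\alpha}}\,dy\,dx\le C\|\nabla^2\phi\|_\infty\Big(\int_E\nu\Big)^{2-\alpha}.
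\]
Here we used $0\le\nu\le1$: the inner integral is largest when the mass fills a disc centered at $x$. By antisymmetry, the other pairs contribute the integral of $\nabla\phi(x)\cdot A(x,y)\nu(x)\nu(y)$ over those pairs. Each of them satisfies $|x-y|\ge\frac d2\jx$, and the claim follows.
\end{proof}

\subsection{A barrier lemma}

The next lemma replaces the pointwise comparison arguments of earlier works. It says that a defect of small mass cannot cross a barrier against the drift $v$.

\begin{lemma}\label{L.barrier}
For each $L\ge1$ there is $\delta_L>0$ with the following property. Let $t_1-t_0\le L$, let $\Phi\in C^2(\overline Q\times[t_0,t_1])$, and let $Z:=\{0\le\Phi\le1\}$. Assume that for each $t\in[t_0,t_1]$:
\begin{enumerate}
\item[(i)] $\jx|\nabla\Phi|+|\nabla^2\Phi|\le L$ on $Z$;
\item[(ii)] $\partial_t\Phi+v\cdot\nabla\Phi\le-L^{-1}\jx^{-2\alpha}$ at a.e.\ point of $Z$ where $\nu>0$;
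\item[(iii)] $\int_{\{\Phi(\cdot,t)>0\}}\nu(\cdot,t)\le\delta_L$, and $M(\jx,t)\le\delta_L$ whenever $\Phi(x,t)>0$.
\end{enumerate}
Then for each $t\in[t_0,t_1]$,
\[
\int_{\{\Phi(\cdot,t)\ge1\}}\nu(\cdot,t)\le2\int_{\{\Phi(\cdot,t_0)>0\}}\nu(\cdot,t_0).
\]
\end{lemma}

\begin{proof}
Write $\delta:=\delta_L$, and let $\mu_*$ be the last integral. Put
\[
s_k:=1-2^{-k},\qquad E_k(t):=\{x\in Q:\Phi(x,t)>s_k\},\qquad \mu_k:=\sup_{t\in[t_0,t_1]}\int_{E_k(t)}\nu(\cdot,t),
\]
and $B:=16^{1/(1-\alpha)}$. Then $\mu_0\le\delta$. Assume that for some $k\ge0$,
\begin{equation}\label{ind}
\mu_j\le\delta B^{-j}\qquad\text{for }0\le j\le k .
\end{equation}
We claim that if $\delta$ is small, depending only on $\alpha$ and $L$, then
\begin{equation}\label{rec}
\mu_{k+1}\le\mu_*+C_L4^k\mu_k^{2-\alpha}.
\end{equation}

Take a smooth nondecreasing $F$ which vanishes on $(-\infty,s_k+2^{-k-2}]$, equals $1$ on $[s_{k+1},\infty)$, and has $|F^{(i)}|\le C2^{ik}$ for $i=1,2$. For $X\ge1$ let $\zeta_X(x):=\zeta(x/X)$, where $\zeta$ is a smooth cutoff equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. We use the test function $\phi:=F(\Phi)\zeta_X$, which has $\|\nabla^2\phi\|_\infty\le C_L4^k$.

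Suppose that $\Phi(x,t)\ge s_k+2^{-k-2}$, as is the case on the support of $\phi$. Then $\min\{\Phi(x,t),1\}\ge s_j+2^{-j-2}$ for each $j\le k$. Let $d_j:=2^{-j-3}/L$. On $Z\cap B(x,d_j\jx)$ we have $|\nabla\Phi|\le2L/\jx$. Since $Q$ is convex, it follows that
\[
Q\cap B(x,d_j\jx)\subseteq E_j(t)\qquad\text{for }0\le j\le k .
\]
Split the integral defining $b_{d_{k+1}}(x,t)$ into the shells $d_{j+1}\jx\le|x-y|<d_j\jx$ with $0\le j\le k$, and the remaining region. By \eqref{Abound}, Lemma~\ref{L.rem}(a), (iii), \eqref{ind} and $B\ge16$,
\begin{equation}\label{bsmall}
b_{d_{k+1}}(x,t)\le C_L\jx^{1-2\alpha}\Big(\delta+\sum_{j=0}^k8^j\mu_j\Big)\le C_L\,\delta\,\jx^{1-2\alpha}.
\end{equation}
Now apply Lemma~\ref{L.drift}, and Lemma~\ref{L.rem}(b) with $d=d_k$ and $E=E_k(t)$. Writing $b:=b_{d_{k+1}}$, we obtain
\begin{align*}
\frac d{dt}\int\nu\phi\le{}&\int\nu\,\zeta_XF'(\Phi)\big(\partial_t\Phi+v\cdot\nabla\Phi+b\,|\nabla\Phi|\big)\\
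&+\int\nu\,F(\Phi)\,(|v|+b)\,|\nabla\zeta_X|+C_L4^k\mu_k^{2-\alpha}.
\end{align*}
The first integral is nonpositive for small $\delta$, by (i), (ii) and \eqref{bsmall}. By (iii), \eqref{Vint} and \eqref{bsmall}, the second is at most $C_L(X^{2-2\alpha-2p}+X^{-2\alpha})$. This tends to zero as $X\to\infty$ because $p>1-\alpha$. Integrating in time and letting $X\to\infty$ proves \eqref{rec}.

For small $\delta$, \eqref{ind} and the choice of $B$ give
\[
C_L4^k\mu_k^{2-\alpha}\le C_L\delta^{2-\alpha}B^{-k}\le\tfrac12\delta B^{-k-1}.
\]
If $2\mu_*\le\delta B^{-k-1}$, then \eqref{ind} holds with $k+1$ in place of $k$. Otherwise $\mu_{k+1}\le2\mu_*$. So either $\mu_k\le2\mu_*$ for some $k$, or $\mu_k\to0$. Since $\{\Phi(\cdot,t)\ge1\}\subseteq E_k(t)$ for every $k$, the lemma follows in both cases.
\end{proof}

\section{Finite time front formation}\label{S.front}

Let $\delta\in(0,1)$ be a small constant that depends only on $\alpha$. It will be fixed by the proofs of Propositions~\ref{P.down} and \ref{P.up}. We say that \emph{$P(r)$ holds at time $t$} if
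\begin{equation}\label{P}
M(r,t)\le\delta\qquad\text{and}\qquad\nu(\cdot,t)=0\ \text{ a.e.\ on }\big\{x\in Q:\max\{r,x_2\}<x_1<16r\big\}.
\end{equation}
We will show that this property passes from each scale to the next smaller one, that a front opens once it holds at all small scales, and that it holds at some large scale to begin with.

If $P(1)$ holds on a time interval and $\{\Phi>0\}\subseteq Q_{16}$, then the two quantities in Lemma~\ref{L.barrier}(iii) are at most $C\delta$. So for the bounded barriers below we only need to check (ii). Their constants $L$ will be absolute, and we take $\delta$ so small that (iii) holds for them.

We will use twice the polynomial
\[
\Pi(x):=8x_1-x_1^2-16x_2=16-(x_1-4)^2-16x_2 .
\]
For $a\le33$, the set $\{x\in Q:a+\Pi(x)\ge0\}$ lies in $\{x_1\le11,\ x_2<4\}$.

\subsection{The collapse to small scales}

\begin{proposition}\label{P.down}
If $\delta$ is small enough, there are $T_*,\kappa>0$ such that the following hold.

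(a) If $P(r)$ holds on $[t_0,t_1]$, then $P(r/2)$ holds on $[t_0+T_*r^{2\alpha},t_1]$.

(b) If $P(r)$ holds on $[0,t_1]$ and $\nu(\cdot,0)=0$ a.e.\ on $(\kappa r,16r)\times(0,16r)$, then $P(r/2)$ holds on all of $[0,t_1]$.
\end{proposition}

\begin{proof}
By scaling and a time shift, we may assume $r=1$ and $t_0=0$. We take $\kappa:=10^{-6}\delta$ and treat the two conditions in \eqref{P} separately.

\medskip\noindent\emph{The density.} Let $\Phi:=17+\Pi$, $\phi:=\Phi_+^3$ and $\mu(t):=\int\nu\phi$. Then $1\le\phi$ on $Q_1$, $\phi\le33^3$ everywhere, and $\mu\le C\delta$. At a.e.\ point with $\nu\phi>0$, property $P(1)$ gives $x_1\le\max\{1,x_2\}<3$. There $\partial_1\Phi\ge2$ and $\partial_2\Phi=-16$, so \eqref{sign} yields
\begin{equation}\label{driftB}
v\cdot\nabla\Phi\le-2|x|^{1-2\alpha},\qquad\text{and hence}\qquad v\cdot\nabla\phi\le-c\,\phi\,|x|^{1-2\alpha}.
\end{equation}
At least half of the integral $\mu$ comes from the region $c\sqrt\mu\le|x|\le5$. Therefore
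\[
\int\nu\phi\,|x|^{1-2\alpha}\ge c\,\mu^\gamma,\qquad\text{where }\gamma:=\max\{1,\tfrac32-\alpha\}.
\]
Lemma~\ref{L.rem} with $d=\frac12$ and $E=Q_{20}$ gives $|\cA_\phi(\nu,\nu)|\le C\delta^{2-\alpha}+C\delta^2$. Thus, by Lemma~\ref{L.drift},
\[
\mu'\le-c\,\mu^\gamma+C\delta^{2-\alpha}.
\]
The key point is that $\gamma<2-\alpha$ for all $\alpha\in(0,1)$. For small $\delta$ we obtain $\mu'\le-c\delta^\gamma$ whenever $\mu\ge\delta/4$. Hence $\mu(t)\le\delta/4$ for all $t\in[C\delta^{1-\gamma},t_1]$. In case (b) we have $\mu(0)\le3\cdot33^3\kappa\le\delta/4$, so the bound holds on all of $[0,t_1]$. At these times $\int_{Q_1}\nu\le\delta/4$. Together with $M(1,t)\le\delta$, this gives $M(\frac12,t)\le\delta$.

\medskip\noindent\emph{The support.} We now use the expanding disc
\[
\Phi(x,t):=a(t)-(x_1-4)^2-x_2^2,\qquad 4\le a\le15,\qquad 0\le a'\le\tfrac1{96},
\]
with $a$ affine. The set $\{\Phi\ge0\}$ lies in $\{\frac18<x_1<8,\ x_2<4\}$. At a.e.\ point of it with $\nu>0$, we have $x_1\le\max\{1,x_2\}<4$. So either $x_1\in(\frac18,1]$ or $x_2\ge1$, and $|x|<6$. By \eqref{sign},
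\[
v\cdot\nabla\Phi\le-2|x|^{-2\alpha}\big((4-x_1)x_1+x_2^2\big)\le-\tfrac1{48}.
\]
This verifies hypothesis (ii) of Lemma~\ref{L.barrier}.

Let $T_1:=11\cdot96$ and $t\in[T_1,t_1]$. Apply the lemma on $[t-T_1,t]$, with $a$ increasing from $4$ to $15$. When $a=4$, the set $\{\Phi>0\}$ lies in $\{x_2<2<x_1<6\}$, where $\nu$ vanishes. When $a=15$, the set $\{\Phi\ge1\}$ contains $[\frac12,1]\times(0,1]$. Hence $\nu(\cdot,t)=0$ a.e.\ on this rectangle. In case (b), the same is true for $t\le T_1$: apply the lemma on $[0,t]$ with $a\equiv15$, and use $\kappa<\frac18$. The rectangle and the region in $P(1)$ together cover the region in $P(\frac12)$.
\end{proof}

\subsection{The opening of the front}

\begin{proposition}\label{P.up}
If $\delta$ is small enough, there is $T^*>0$ such that the following holds. If $P(2^{-n}r)$ holds on $[t_0,t_1]$ for all $n\ge0$, then $\nu(\cdot,t)=0$ a.e.\ on $Q_{2r}$ for each $t\in[t_0+T^*r^{2\alpha},t_1]$.
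\end{proposition}

\begin{proof}
Let $T_2:=31\cdot72$ and $\rho_n:=2^{-n}r$. We claim that
\begin{equation}\label{double}
\int_{Q_{2\rho_n}}\nu(\cdot,s+T_2\rho_n^{2\alpha})\le2\int_{Q_{\rho_n}}\nu(\cdot,s)
\end{equation}
whenever both times lie in $[t_0,t_1]$.

By scaling, we may assume $\rho_n=1$. The hypothesis then shows that $\nu$ vanishes on the whole triangle $\{x_2<x_1<16\}$. Let $\Phi:=a(t)+\Pi$, where $a$ increases from $2$ to $33$ on $[s,s+T_2]$ at the rate $\frac1{72}$. At a.e.\ point with $0\le\Phi\le1$ and $\nu>0$, we have $x_1\le x_2<4$ and
\[
16x_2=a+x_1(8-x_1)-\Phi\ge1 .
\]
So \eqref{sign} gives $v\cdot\nabla\Phi\le-|x|^{-2\alpha}\le-\frac1{36}$, and Lemma~\ref{L.barrier} applies. When $a=2$, the conditions $\Phi>0$ and $x_1\le x_2$ force $8x_2<2$, and hence $x\in Q_1$. When $a=33$, we have $\Phi\ge1$ on $Q_2$. This proves \eqref{double}.

Put $T^*:=T_2\sum_{n\ge0}2^{-2\alpha n}$. For $t\in[t_0+T^*r^{2\alpha},t_1]$ we may apply \eqref{double} successively with $n=0,1,\dots,N$. This yields
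\[
\int_{Q_{2r}}\nu(\cdot,t)\le2^{N+1}|Q_{\rho_N}|=2^{1-N}r^2,
\]
and it remains to let $N\to\infty$.
\end{proof}

\subsection{The large scales}

The constant $\delta$ is now fixed.

\begin{proposition}\label{P.start}
There is $c_0\in(0,\frac1{17})$ such that the following holds under the hypotheses of Theorem~\ref{T.main}. If $\eps/c_0\le r\le c_0R$, then $P(r)$ holds at all times of existence in $[0,c_0r^{2\alpha}]$.
\end{proposition}

\begin{proof}
By scaling, we may assume $r=1$. Thus $\eps\le c_0$, $R\ge1/c_0$, and $t\le c_0$.

Use \eqref{weak} with a rescaled cutoff that equals $1$ on $Q_\sigma$ and vanishes outside $\overline{Q_{2\sigma}}$. For $2\sigma\le R$ this gives $\int_{Q_\sigma}\nu(\cdot,t)\le2\sigma\eps+Ct\sigma^{2-2\alpha}$. For larger $\sigma$ we only use $\nu\le1$. Hence
\begin{equation}\label{Mstart}
M(\rho,t)\le\frac{2\eps}\rho+\frac{Ct}{\rho^{2\alpha}}+\Big(\frac{2\rho}R\Big)^\alpha .
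\end{equation}
This proves the first condition in $P(1)$ when $c_0$ is small. For the second one we consider two cases.

\medskip\noindent\emph{The case $\alpha<\frac12$.} By \eqref{ubound}, $|u|\le C_0$ on $\{|x|\le24\}$. For $z\in[1,16]\times[0,16]$ let
\[
\phi(x,t):=\big((\tfrac12-C_0t)^2-|x-z|^2\big)_+^3,\qquad 0\le t\le\tfrac1{4C_0}.
\]
Then $\frac d{dt}\int\nu\phi=\int\nu(\partial_t\phi+u\cdot\nabla\phi)\le0$, and $\int\nu\phi$ vanishes at $t=0$. So $\nu(\cdot,t)=0$ near each such $z$.

\medskip\noindent\emph{The case $\alpha\ge\frac12$.} Now $R=\infty$. The speed along the wall is infinite, so we must also exclude an influx of defect from infinity.

Since $p>1-\alpha$, we can fix $n$ such that
\[
\lambda:=1+p+\dots+p^{n-1}>1/\alpha .
\]
We require $c_0\le2^{-n-3}$. For $0\le j\le n$ put
\[
W_j:=(2^{-j-3},2^j)\times(0,2^j),\qquad m_j(t):=\sup_{s\le t}\int_{W_j}\nu(\cdot,s).
\]
Then $\nu(\cdot,0)=0$ on $W_n$. For $j<n$, take a cutoff $\phi_j$ that equals $1$ on $W_j$ and whose support has positive distance from $Q\setminus W_{j+1}$. Apply Lemma~\ref{L.drift}, \eqref{Vint}, and Lemma~\ref{L.rem} with $E=W_{j+1}$ and a small fixed $d$. As $M\le1$ and $m_{j+1}\le|W_n|$, we get
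\[
m_j(t)\le Ct\big(m_{j+1}(t)^p+m_{j+1}(t)^{2-\alpha}+m_{j+1}(t)\big)\le Ct\,m_{j+1}(t)^p .
\]
It follows that $m_0(t)\le Ct^\lambda$. The same argument applies to $\omega(\sigma x,\sigma^{2\alpha}t)$ for each $\sigma\ge1$, and gives
\[
\int_{\sigma W_0}\nu(\cdot,t)\le C\sigma^{2-2\alpha\lambda}t^\lambda .
\]
The sets $2^iW_0$ with $i\ge0$ cover the wedge $\{4x_1>1+x_2\}$, and $2\alpha\lambda>2$. Summing over $i$, we obtain
\begin{equation}\label{wedge}
\int_{\{4x_1>1+x_2\}}\nu(\cdot,t)\le Ct^\lambda .
\end{equation}

We now apply Lemma~\ref{L.barrier} to $\Phi(x):=\frac{4x_1}{1+x_2}-1$. On $Z$ the quantities $x_1$, $1+x_2$ and $\jx$ are comparable, so (i) holds. Since $x_1\partial_1\Phi\ge1$ on $Z$, (ii) follows from \eqref{sign}. If $c_0$ is small, (iii) follows from \eqref{wedge} and from \eqref{Mstart} with $R=\infty$. Finally, $\nu(\cdot,0)=0$ on $\{\Phi>0\}$ because $\eps<\frac14$. We conclude that $\nu(\cdot,t)=0$ a.e.\ on $\{2x_1\ge1+x_2\}$. This set contains $\{x_1>\max\{1,x_2\}\}$.
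\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Existence is Proposition~\ref{P.exist}. Let $\omega$ be any admissible solution, and fix a time $t$ of its existence with $C\eps^{2\alpha}\le t\le cR^{2\alpha}$. Put
\[
r_0:=(t/c_0)^{1/2\alpha},\qquad r_n:=2^{-n}r_0 .
\]
If $C$ is large and $c$ is small, then $\eps/c_0\le r_0\le c_0R$. By Proposition~\ref{P.start}, $P(r_0)$ holds on $[0,t]$.

Let $n_0\ge0$ be the smallest integer with $\kappa r_{n_0}<\eps$. By \eqref{data} and Proposition~\ref{P.down}(b), $P(r_n)$ holds on $[0,t]$ for all $n\le n_0$. By Proposition~\ref{P.down}(a), $P(r_n)$ then holds for every $n\ge0$ on $[t_*,t]$, where
\[
t_*:=T_*\sum_{n\ge n_0}r_n^{2\alpha}\le\frac{T_*}{1-2^{-2\alpha}}\Big(\frac\eps\kappa\Big)^{2\alpha}.
\]
For large $C$ we have $t_*\le t/2$. Choose $n_1$, depending only on $\alpha$, with $T^*2^{-2\alpha n_1}\le c_0/2$. Then $T^*r_{n_1}^{2\alpha}\le t/2$, and Proposition~\ref{P.up} gives $\nu(\cdot,t)=0$ a.e.\ on $Q_{2r_{n_1}}$. Since $r_{n_1}$ is a fixed multiple of $t^{1/2\alpha}$ and $\omega$ is odd, this is \eqref{front}.
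\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.cont}]
If $\omega(\cdot,t)$ were continuous in $D$ for all $t<T$, then $\omega$ would be admissible by Lemma~\ref{L.auto}. This contradicts \eqref{front} at $t=C\eps^{2\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.stable}]
Let $\omega_n\to\omega$ be as in the proof of Proposition~\ref{P.exist}, with velocities $u_n$. The functions $\nu_n:=\big(1-\frac{\omega_n}{1-\eta}\big)_+$ on $Q$ are transported by $u_n$. Since $\alpha<\frac12$, the velocities $u_n(\cdot,t)$ converge to $u(\cdot,t)$ pointwise, and they satisfy \eqref{ubound} uniformly. Along a further subsequence, $\nu_n(\cdot,t)$ converges weak-$*$ for each $t$. In this proof we denote the limit by $\nu$. It satisfies
\begin{equation}\label{trans}
\frac d{dt}\int\nu\phi=\int\nu\,(\partial_t\phi+u\cdot\nabla\phi),
\end{equation}
and $\nu(\cdot,0)=0$ on $(\eps,R)\times(0,R)$. The inequalities
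\[
0\le\nu\le1,\qquad|\omega-(1-\nu)|\le\eta,\qquad\omega\ge(1-\eta)(1-\nu)
\]
hold for $\omega_n,\nu_n$ and pass to the limit.

Write $u=u[1-\nu]+e$. By \eqref{ubound}, $|e|\le C\eta|x|^{1-2\alpha}$, and this bound is invariant under scaling. Since $u[1-\nu]$ is divergence free and tangent to $\partial Q$,
\[
\int\nu\,u[1-\nu]\cdot\nabla\phi=-\cN_\phi(1-\nu).
\]
By \eqref{alg} and \eqref{trans}, $\nu$ therefore satisfies \eqref{drift} with $v+e$ in place of $v$.

We have $|v+e|\le C|V|$ by \eqref{Vlow}, so Lemma~\ref{L.barrier} holds with $v+e$ in (ii). The three functions $\Phi$ in Propositions~\ref{P.down} and \ref{P.up} satisfy $|e\cdot\nabla\Phi|\le C\eta|x|^{1-2\alpha}$ on $Q_{16}$. For small $\eta$, this uses up at most half of the margin in \eqref{driftB} and in the two verifications of (ii). So both propositions hold for $\nu$, with different constants. For $\alpha<\frac12$, the proof of Proposition~\ref{P.start} needs only \eqref{trans} and \eqref{ubound}. The proof of Theorem~\ref{T.main} now gives $\nu(\cdot,t)=0$ a.e.\ on $Q_{ct^{1/2\alpha}}$, and hence $\omega(\cdot,t)\ge1-\eta$ there.
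\end{proof}

\end{document}
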